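\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,bm}
\newcommand{\B}[1]{{\bm{#1}}}
\newcommand{\Eq}[1]{Eq.~(\ref{#1})}
\newcommand{\ep}{\varepsilon}
\begin{document}

\title{Anomalous Scaling in the Nonlinear Problem: Bounded Exponents for the Navier-Stokes Equations with Arbitrarily Weak Random Advection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perturb the three-dimensional Navier-Stokes equations by a random advection that conserves energy, introduces no dimensional parameter in the inertial range, and is slower than the nonlinear term by a factor $\ep^2$ at every scale. Dimensional analysis still predicts $\zeta_n=n/3$ for the exponents of the longitudinal structure functions. We prove that $\zeta_n\le C/\ep^2$ for all $n$, so that Kolmogorov scaling fails however weak the perturbation is. No closure or expansion is used. The unperturbed case $\ep=0$ remains open.
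\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Turbulent velocity differences do not scale as dimensional analysis says they should. The evidence for this is decades old, but its theoretical explanation has rested mostly on linear models, in which a field is carried by a prescribed random flow. Procaccia and Sreenivasan \cite{PS} counted the theory of these models among the main successes of the subject. They left open whether it bears on the nonlinear problem, where the velocity carries itself.

We answer this question for equations that contain the full three-dimensional nonlinearity and the pressure, together with an arbitrarily small random advection. The added term respects the conservation of energy and momentum and the scaling symmetries of the Euler equations, so it favors no particular exponent. Nevertheless, in its presence the exponents cannot grow with the order beyond a fixed constant.

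Section \ref{problem} recalls earlier work, defines the equations and states the result. In Sect.~\ref{rings} we introduce a convenient measure of the roughness of a velocity field. Section \ref{focus} contains the deterministic part of the argument, an explicit stirring that amplifies velocity differences through the pressure. In Sect.~\ref{cost} we bound from below the probability that the noise performs this stirring in the presence of the nonlinearity, and in Sect.~\ref{exponents} we deduce the bound on the exponents. We close with the questions that remain.

\section{Anomalous Scaling in the Nonlinear Problem}
\label{problem}

\subsection{What is known}

Kolmogorov's theory \cite{K41} predicts that the $n$th moment of the velocity difference across a distance $R$ scales like $R^{\zeta_n}$ with $\zeta_n=n/3$. For a scalar in Kraichnan's white-in-time flow \cite{Kra}, departures from the dimensional exponents were traced to zero modes and computed perturbatively \cite{GK,CFKL}. Instanton calculations predicted that the exponents saturate at high order \cite{Che,BL}. The zero-mode picture was carried over to a passive vector with pressure \cite{AP}, and it was argued that suitable linear models share their exponents with the nonlinear ones \cite{ABBPT}.

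Recently some of this has become rigorous. Armstrong and Zahedi \cite{AZ} proved anomalous scaling for a steady scalar in a random flow with a small scaling parameter. Bagnara and Pappalettera \cite{BP} found the sharp high-order regularity of the Kraichnan scalar for rough initial data. Both problems are linear.

The work closest to ours is that of Mailybaev \cite{Mai}, which follows Ref.~\cite{MT}. It computes anomalous exponents perturbatively in a nonlinear, energy-conserving, scale-invariant stochastic shell model. Such a model has neither pressure nor spatial transport. Anomalous scaling is a theorem for the Burgers equation \cite{Bor}, which has no pressure either. For incompressible flow there are specially constructed intermittent Euler solutions \cite{NV}, and theorems that deduce intermittency from an assumed concentration of the dissipation \cite{DI}. We know of no earlier proof of anomalous scaling that applies to all solutions of an incompressible equation dominated by the Navier-Stokes nonlinearity. On the empirical side, saturation has been reported for transverse exponents in simulations \cite{ISY} and for longitudinal ones in a shear flow experiment \cite{GB}.

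\subsection{The equations of motion}

Consider a solenoidal velocity field $\B u(\B x,t)$ of zero mean in the periodic unit cube. We write $(\cdot,\cdot)$ for the $L^2$ product, $\langle\cdots\rangle$ for the ensemble average, $B(\B y,r)$ for a ball, and ${\cal P}$ for the projection on solenoidal fields. Advection by a solenoidal field $\B\sigma$, pressure included, is the antisymmetric operator
$$
{\cal L}_{\B\sigma}\B u={\cal P}(\B\sigma\cdot\B\nabla\B u)\ .
$$
Let $U_R(\B y)$ be the root-mean-square deviation of $\B u$ from its mean over $B(\B y,2R)$. This is the instantaneous velocity of the motions of size $R$ near $\B y$.

Fix a smooth radial function $G$ of unit integral, supported in the unit ball, and put $G_R=R^{-3}G(\cdot/R)$. The random advection is a superposition of eddies labeled by $\alpha=(R,\B y,i)$,
\begin{equation}
\B\sigma_\alpha=\ep\,\frac{\sqrt{U_R(\B y)}}{R}\,\B\chi_\alpha\ ,\qquad
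\B\chi_\alpha(\B x)=(\B\nabla G)\Big(\frac{\B x-\B y}{R}\Big)\times\B e_i\ .
\label{eddies}
\end{equation}
Here $0<\ep\le1$, $i=1,2,3$, and $R$ runs over the powers of 2 between a cutoff $r_\nu>0$ and $1/8$. We abbreviate $\int d\alpha=\sum_R\sum_i\int d\B y$. With $W(d\alpha,dt)$ a standard white noise, the equations of motion read, in It\^o form,
\begin{equation}
d\B u+{\cal P}(\B u\cdot\B\nabla\B u)\,dt=(\nu\nabla^2\B u+\B f)\,dt
-\int{\cal L}_{\B\sigma_\alpha}\B u\;W(d\alpha,dt)
+\frac12\int{\cal L}_{\B\sigma_\alpha}^2\B u\;d\alpha\,dt\ .
\label{NS}
\end{equation}
The forcing $\B f$ is any solenoidal, non-anticipating field of zero mean with $|\B\nabla\B f|\le F$. It may be steady, random or absent.

Noise of this type is familiar from modeling under location uncertainty, where amplitudes tied to the local flow have also been considered \cite{Mem}. By antisymmetry the last two terms together change neither the energy nor the momentum, in any realization. The eddies of size $R$ produce a diffusivity of order $\ep^2RU_R$, so their rate is $\ep^2$ times the nonlinear rate $U_R/R$. Away from the cutoffs, the unforced inviscid equation is Galilean invariant and is unchanged by $\B x\to2\B x$, $\B u\to\mu\B u$, $t\to2t/\mu$ for {\em every} $\mu>0$. Since $\ep$ is a pure number, the dimensional argument for $\zeta_n=n/3$ applies to \Eq{NS} exactly as it does at $\ep=0$.

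By a solution we mean an adapted process, weakly continuous in $L^2$, which for every smooth solenoidal $\B\varphi$ obeys
\begin{eqnarray}
d(\B u,\B\varphi)&=&D[\B\varphi]\,dt+\int(\B u,\B\sigma_\alpha\cdot\B\nabla\B\varphi)\,W(d\alpha,dt)\ ,\label{weak}\\
D[\B\varphi]&=&(\B u,\B u\cdot\B\nabla\B\varphi)+\nu(\B u,\nabla^2\B\varphi)+(\B f,\B\varphi)
+\frac12\int(\B u,{\cal L}^2_{\B\sigma_\alpha}\B\varphi)\,d\alpha\ .\nonumber
\end{eqnarray}
For $\nu>0$ such solutions are provided by the usual Galerkin and compactness method \cite{FG}. Indeed, truncating each ${\cal L}_{\B\sigma_\alpha}$ on both sides preserves the energy balance, and the fields $\B\sigma_\alpha$ depend continuously on $\B u\in L^2$. We shall need neither uniqueness nor smoothness.

\subsection{The result}

Fix a time $T>0$ and any sequence of solutions along which $\nu\to0$ and $r_\nu\to0$, with $\ep$ and $F$ fixed. We assume only that the initial large-scale motion does not disappear in the limit: for some $c_*>0$,
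\begin{equation}
{\rm Prob}\big\{\|\B u(0)\|_{H^{-1}}\ge c_*\big\}\ge c_*\quad\hbox{for all }\nu\ .
\label{init}
\end{equation}
This covers any fixed nonzero initial field, as well as stationary states with nonvanishing large-scale fluctuations. The longitudinal structure functions are
\begin{equation}
S_n(R)=\frac1T\int_0^T\!dt\int d\B x\int\frac{d\B e}{4\pi}\,
\big\langle\big|[\B u(\B x+R\B e,t)-\B u(\B x,t)]\cdot\B e\big|^n\big\rangle\ ,
\end{equation}
where $\B e$ ranges over the unit sphere. We do not assume that they are power laws. Instead, $\zeta_n$ denotes the supremum of those $\zeta\le n$ for which
\begin{equation}
S_n(R)\le{\rm const}\cdot R^{\zeta}\quad\hbox{for all }R\le1\ ,
\label{hyp}
\end{equation}
with a constant independent of $\nu$ (and $\zeta_n=-\infty$ if there are none). When an inertial-range power law is followed by a steeper viscous range, this is the usual exponent.

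\medskip\noindent{\bf Theorem}: {\em There is a constant $C$, depending only on $G$, such that every sequence of solutions satisfying (\ref{init}) has}
\begin{equation}
\zeta_n\le C/\ep^2\qquad\hbox{\em for all }n\ge1\ .
\label{main}
\end{equation}
{\em In particular $\zeta_n<n/3$ for all $n>3C/\ep^2$.}
\medskip

As in the instanton approach \cite{Che,BL}, we bound high moments from below by following one favorable history of the noise. The new difficulty is that during a rare event the typical statistics say nothing about the nonlinear term. We get around this by always stirring the most singular eddy in the whole flow. The nonlinearity can then spoil the stirring only by producing a still more singular eddy, which serves our purpose equally well.

\section{Measuring the Velocity with Rings}
\label{rings}

Throughout, $\lesssim$ and $C$ involve constants that depend only on $G$ and, from Sect.~\ref{cost} on, on the fixed fields constructed in Sect.~\ref{focus}. It is essential that they do not depend on the exponent $h\in(0,1/2]$ introduced next.

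Decompose $\B u=\sum_{j\ge0}\B u_j$ into Littlewood-Paley shells with $2^{j-1}\le|\B k|\le2^{j+1}$ \cite{BCD}, and put $|\B u|_h=\sup_j2^{jh}\|\B u_j\|_\infty$. Summing over the shells gives
\begin{equation}
|\B u(\B x)-\B u(\B y)|\lesssim h^{-1}|\B u|_h|\B x-\B y|^h\ ,\qquad U_R\lesssim h^{-1}|\B u|_hR^h\ .
\label{holder}
\end{equation}
Smooth test fields of zero mean do not lose the factor $1/h$. If $\int\B\Phi=0$ and $\ell\le1$, then
\begin{equation}
|\B\Phi|+\ell|\B\nabla\B\Phi|\le\frac{\ell}{(\ell+|\B x-\B y|)^4}
\quad\Longrightarrow\quad|(\B u,\B\Phi)|\lesssim|\B u|_h\,\ell^h\ .
\label{test}
\end{equation}
To see this, consider first $2^j\ell\ge1$. Then $|(\B u_j,\B\Phi)|\lesssim2^{-j}\|\B u_j\|_\infty\|\B\nabla\B\Phi\|_1\lesssim(2^j\ell)^{-1}\|\B u_j\|_\infty$. For $2^j\ell<1$ use the zero mean and $|\B u_j(\B x)-\B u_j(\B y)|\lesssim(2^j|\B x-\B y|)^{3/4}\|\B u_j\|_\infty$, which give $|(\B u_j,\B\Phi)|\lesssim(2^j\ell)^{3/4}\|\B u_j\|_\infty$. Both sums converge uniformly in $h\le1/2$.

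We shall also need a standard property of the pressure. If $\B\Phi$ is supported in a ball of radius $R$, the singular integral representation of ${\cal P}$ gives
\begin{equation}
\|\nabla^k{\cal P}\B\Phi\|_\infty\lesssim\|\nabla^k\B\Phi\|_\infty+R\|\nabla^{k+1}\B\Phi\|_\infty\ .
\label{press}
\end{equation}
Apply this with $k=1,2$ to $\B\chi_\alpha\cdot\B\nabla\B\varphi$. Then apply (\ref{test}) to $\B\chi_\alpha\cdot\B\nabla{\cal L}_{\B\chi_\alpha}\B\varphi$, which has zero mean and is supported in a ball of radius $R$. The result is
\begin{equation}
|(\B u,{\cal L}_{\B\chi_\alpha}^2\B\varphi)|\lesssim|\B u|_h\,R^{2+h}\max_{0\le k\le3}R^k\|\nabla^{k+1}\B\varphi\|_\infty\ .
\label{small}
\end{equation}

Now take cylindrical coordinates $(\rho,\vartheta,z)$. By a {\em ring} we mean a smooth field $\B\phi=g(\rho,z)\B e_\vartheta$ with $g\ge0$ and $\int g\,d\B x=1$, supported in the part of the unit ball where $\rho\ge1/4$. For any field $\B\psi$ supported in the unit ball, and any rotation $O$, write
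$$
\B\psi_{\B y,\ell,O}(\B x)=\ell^{-3}\,O\B\psi\big(O^{-1}(\B x-\B y)/\ell\big)\ .
$$
Thus $(\B u,\B\phi_{\B y,\ell,O})$ is the mean swirl velocity around a ring of size $\ell$. Our measure of roughness is
\begin{equation}
N_h(\B u)=\sup_{\B y,\;O,\;\ell\le1/100}\ \ell^{-h}\,|(\B u,\B\phi_{\B y,\ell,O})|\ .
\label{norm}
\end{equation}
For a given ring, (\ref{test}) bounds $N_h$ by a multiple of $|\B u|_h$. Conversely,
\begin{equation}
|\B u|_h\lesssim N_h(\B u)\ ,\quad\hbox{with a constant that is the same for all rings.}
\label{conv}
\end{equation}
Indeed $\B\phi=\B\nabla\times(\Psi\B e_z)$ with $\Psi=\int_\rho^\infty g\,d\rho'\ge0$. The function $\Psi$ is supported in the unit ball, and $\int\Psi=\frac12\int\rho g$ lies between $1/8$ and $1/2$. Hence on $|\B k|\le1$ its Fourier transform has real part at least $(\cos1)/8$, and all its partial derivatives are bounded by $1/2$. By (\ref{norm}), each component of the vorticity $\B\omega$, smoothed with a rotated copy of $\Psi$ at scale $\ell$, is at most $N_h\ell^{h-1}$. Choose $\ell=2^{-j}/100$ and divide by the transform of $\Psi$ on the $j$th shell. This gives $\|\B\omega_j\|_\infty\lesssim2^{j(1-h)}N_h$, and (\ref{conv}) follows from the Biot-Savart law.

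\section{Focusing by the Pressure}
\label{focus}

Advection cannot increase the range of a scalar. It can increase the range of a solenoidal vector, because the pressure moves energy between fluid elements. Concentration of a passive vector has been observed in Ref.~\cite{KW}. We need an exact version of the effect that can be repeated indefinitely, and we state it for the test fields.

\medskip\noindent{\bf The focusing property}: {\em There are a ring $\B\phi$, a number $\lambda\in[1/4,1)$, and smooth families of solenoidal fields $\B\psi^s,\B b^s$, $0\le s\le1$, supported in the unit ball away from the axis, such that $\B\psi^0=\B\phi$,}
\begin{equation}
\partial_s\B\psi^s+\B b^s\cdot\B\nabla\B\psi^s=\B\nabla p^s
\label{path}
\end{equation}
{\em with $p^s$ supported in the unit ball, and, for all $\B u,\B y,O$, all $\ell\le1/100$ and all $0<h\le1/2$,}
\begin{equation}
|(\B u,\B\psi^1_{\B y,\ell,O})|\le\lambda\,N_h(\B u)\,\ell^h\ .
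\label{gain}
\end{equation}

If $\B u$ were advected by $\B b^s$ alone, $(\B u,\B\psi^s)$ would be conserved. Starting from the ring that realizes the supremum in (\ref{norm}), such a stirring would therefore multiply $N_h$ by at least $1/\lambda$.

The construction has three stages. We use the variable $a=\rho^2/2$, for which $d\B x=da\,d\vartheta\,dz$. Fix a smooth $g_0(a,z)\ge0$, supported in $1<a<2$, $|z|<1$, with $\int g_0\,d\B x=1$. Let $M$ be a large number. The ring is $g_0(a-M,z)\B e_\vartheta$. Its radius is about $\sqrt{2M}$, and at the end we divide all lengths by $2\sqrt{2M}$, keeping the normalization, so that everything fits into the unit ball.

\medskip\noindent{\bf Contracting the ring}:
For any $H(a,z)$ the field $\B b=\rho^{-1}(\partial_zH)\B e_\rho-(\partial_aH)\B e_z$ is solenoidal. It acts on $g\B e_\vartheta$ by advecting $g$ as a scalar, with no pressure. Take $H=-Mz$ on $1\le a\le M+2$, $|z|\le1$, cut off smoothly within distance $1/2$ of this rectangle. Then $g_0(a-(1-s)M,z)\B e_\vartheta$ solves \Eq{path}. This brings the ring to $g_0\B e_\vartheta$.

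\medskip\noindent{\bf Redistributing the energy}:
Next take a differential rotation $\B b=\Omega(a,z,s)\rho\,\B e_\vartheta$. For axisymmetric $\B\psi$, \Eq{path} becomes
\begin{equation}
\partial_s\psi_\rho-\Omega\psi_\vartheta=\rho\,\partial_ap\ ,\qquad
\partial_s\psi_\vartheta+\Omega\psi_\rho=0\ ,\qquad
\partial_s\psi_z=\partial_zp\ .
\label{axi}
\end{equation}
Let $\Pi(a,z,s)$ be smooth, small, zero at $s=0$, and compactly supported in $\{g_0>0\}$. Then
\begin{eqnarray}
&&\psi_\rho=-\rho^{-1}\partial_z^2\Pi\ ,\qquad\psi_z=\partial_a\partial_z\Pi\ ,\qquad p=\partial_a\partial_s\Pi\ ,\nonumber\\
&&\psi_\vartheta^2=g_0^2-\psi_\rho^2-2\int_0^s(\partial_z^2\Pi)(\partial_a^2\partial_s\Pi)\,ds'\ ,\qquad
\Omega=\frac{\partial_s\psi_\rho-\rho\,\partial_a^2\partial_s\Pi}{\psi_\vartheta}
\label{exact}
\end{eqnarray}
is an exact solution, with $\psi_\vartheta$ the nonnegative root. Incompressibility, $\partial_a(\rho\psi_\rho)+\partial_z\psi_z=0$, and the first and third of Eqs.~(\ref{axi}) hold by inspection. The second follows by differentiating $\psi_\vartheta^2$. For small $\Pi$ we have $\psi_\vartheta>0$ on its support, and outside it $\Omega=0$.

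We let $\Pi$ run around a closed loop, as is customary in control theory:
$$
\Pi=\delta\,[\mu_1(s)\Pi_1+\mu_2(s)\Pi_2]\ ,\qquad\mu_i(0)=\mu_i(1)=0\ ,\qquad\oint\mu_1\,d\mu_2=1\ .
$$
On a line of constant $z$ the function $1/g_0$ diverges at both ends of each interval where $g_0>0$. Hence $\partial_a^2(1/g_0)>0$ on some open set. Choose $\Pi_2\ge0$, not identically zero, with support in that set. Choose $\Pi_1$ equal to $z^2/2$ near the support of $\Pi_2$, and take $\delta$ small. At the end of the loop \Eq{exact} gives $\B\psi=g_1\B e_\vartheta$ with $g_1^2=g_0^2-2\delta^2\partial_a^2\Pi_2$. By concavity of the square root and integration by parts,
\begin{equation}
m_1\equiv\int g_1\,d\B x\le1-\delta^2\int\Pi_2\;\partial_a^2(1/g_0)\,d\B x<1\ .
\label{mass}
\end{equation}
The $L^2$ norm of the test field is unchanged, but its $L^1$ norm has decreased. Note that $g_1$ and $m_1$ do not depend on $M$.

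\medskip\noindent{\bf Returning to rings}:
It remains to express $g_1\B e_\vartheta$ through small copies of the original ring. For each $(a',z')$, shrink that ring by the factor $\sqrt{a'/M}$, keep its integral equal to one, and shift it along the axis by $z'$. Its point $(M+a_0,z_0)$ goes to
\begin{equation}
\big(a'(1+a_0/M)\,,\ z'+z_0\sqrt{a'/M}\,\big)\ .
\label{map}
\end{equation}
Superpose these copies with the weight $2\pi g_1(a',z')\,da'dz'$, whose total is $m_1$, and call the result $\tilde g\,\B e_\vartheta$. Equivalently, $\tilde g$ is the image of the density $g_1$ under the map (\ref{map}), averaged over $(a_0,z_0)$ with the weight $2\pi g_0$. These maps tend smoothly to the identity as $M\to\infty$, so $\tilde g\to g_1$ in $C^1$, with supports in a fixed ball.

The first two stages, joined and smoothly reparametrized, define $\B\psi^s$ and $\B b^s$. In (\ref{gain}) the superposition contributes at most $m_1N_h\ell^h$, since all the copies are smaller than the original ring. The remainder $(g_1-\tilde g)\B e_\vartheta$ has zero mean and is also smaller in extent than that ring. By (\ref{test}) and (\ref{conv}) it contributes at most $C\|g_1-\tilde g\|_{C^1}N_h\ell^h$, with $C$ independent of $M$ and $h$. Fixing $M$ large enough proves (\ref{gain}). From now on this ring is used in (\ref{norm}).

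\section{The Probability of One Amplification}
\label{cost}

Put $\gamma=\lambda^{-1/2}\in(1,2]$. In this section we consider a solution that is continuous in time in the norm $|\cdot|_h$, a property that will be checked in Sect.~\ref{exponents}.

\medskip\noindent{\bf The amplification step}: {\em There are constants $c_0,C_1,C_2>0$ with the following property. Let $K>0$ and}
\begin{equation}
0<\tau\le\frac{c_0}{h^{-1}+F/K^2}\ .
\label{tau}
\end{equation}
{\em Suppose that at a stopping time $t_0\le T-C_1\tau/K$ there is a ring with}
\begin{equation}
|(\B u,\B\phi_{\B y_0,\ell,O})|\ge U_*\equiv K\ell^h\ ,\qquad r_\nu\le\ell\le1/100\ ,\qquad\nu\le\ell U_*\ .
\label{start}
\end{equation}
{\em Then, conditionally on the past, $N_h$ reaches $\gamma K$ by the time $t_0+C_1\tau/K$ with probability at least $\exp[-C_2/(\ep^2\tau)]$.}
\medskip

We may assume $N_h<\gamma K$ at $t_0$. Changing the sign of the test fields if necessary, we take the product in (\ref{start}) to be positive.

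\subsection{A frame that moves with the eddy}

To remove the sweeping we use a quasi-Lagrangian frame \cite{BeL}. Its center $\B Y$ starts at $\B y_0$ and obeys
\begin{equation}
d\B Y=[(G_\ell*\B u)(\B Y)+\B v(\B Y)]\,dt+\int\B c_\alpha\,W(d\alpha,dt)\ ,\qquad
\B v(\B x)=\frac12\int\B c_\alpha\cdot\B\nabla\B\sigma_\alpha(\B x)\,d\alpha\ .
\end{equation}
Here $\B c_\alpha=\B\sigma_\alpha(\B Y)$ for $R>\ell$ and $\B c_\alpha=0$ for $R\le\ell$. The coefficients are smooth in $\B Y$, so this equation has a unique solution. The stirring is timed by the local turnover rate,
\begin{equation}
\dot s=\frac{V}{\tau\ell}\ ,\qquad V=U_{2\ell}(\B Y)\ ,\qquad s(t_0)=0\ .
\label{clock}
\end{equation}
Write $\B\psi=\B\psi^s_{\B Y,\ell,O}$ and $X=(\B u,\B\psi)$. We stop at the first time $t_1$ at which $s=1$, or $X=U_*/2$, or $N_h=\gamma K$. Since $\B\psi$ has zero mean, the Cauchy-Schwarz inequality gives $X\lesssim V$. Together with (\ref{holder}) and (\ref{test}) this shows that, until $t_1$,
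\begin{equation}
X\lesssim U_*\ ,\qquad U_*\lesssim V\lesssim U_*/h\ .
\label{range}
\end{equation}
In particular $t_1-t_0\le C_1\tau\ell/U_*\le C_1\tau/K$.

It\^o's formula applies to $X$, as one sees by expanding $\B\psi$ in its rapidly convergent Fourier series and using \Eq{weak}. The second-order terms combine according to
$$
\tfrac12{\cal L}_{\B\sigma}^2-{\cal L}_{\B\sigma}{\cal L}_{\B c}+\tfrac12{\cal L}_{\B c}^2
=\tfrac12{\cal L}_{\B\sigma-\B c}^2+\tfrac12{\cal L}_{\B c\cdot\B\nabla\B\sigma}\ ,
$$
where the last term is the origin of $\B v$. Using \Eq{path} we find
\begin{eqnarray}
dX&=&[I_1+I_2+I_3-(\B u,\B b\cdot\B\nabla\B\psi)]\,dt
+\int\big(\B u,(\B\sigma_\alpha-\B c_\alpha)\cdot\B\nabla\B\psi\big)\,W(d\alpha,dt)\ ,\label{dX}\\
I_1&=&\big(\B u,[\B u-(G_\ell*\B u)(\B Y)+\B v-\B v(\B Y)]\cdot\B\nabla\B\psi\big)\ ,\nonumber\\
I_2&=&\frac12\int(\B u,{\cal L}^2_{\B\sigma_\alpha-\B c_\alpha}\B\psi)\,d\alpha\ ,\qquad
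I_3=\nu(\B u,\nabla^2\B\psi)+(\B f,\B\psi)\ ,\nonumber
\end{eqnarray}
with $\B b(\B x)=\dot s\,\ell\,O\B b^s(O^{-1}(\B x-\B Y)/\ell)$.

\subsection{Bounding the nonlinearity and the noise}

\noindent{\bf The term $I_1$}:
By incompressibility a constant may be subtracted from the first factor $\B u$. The part quadratic in $\B u$ is then $\lesssim V^2/\ell\lesssim U_*V/(h\ell)$. From Eqs.~(\ref{eddies}) and (\ref{holder}),
\begin{equation}
|\B\nabla\B v|\lesssim\sum_{R>\ell}\frac{\sup U_R}{R}\lesssim\frac{U_*}{h\ell}\ .
\label{largesum}
\end{equation}
The field $[\B v-\B v(\B Y)]\cdot\B\nabla\B\psi$ has zero mean, so by (\ref{test}) the rest of $I_1$ is $\lesssim U_*^2/(h\ell)$.

\medskip\noindent{\bf Large eddies in $I_2$}:
For $R>\ell$ only the eddies with $|\B y-\B Y|\le2R$ contribute. Put $\tilde{\B\chi}=\B\chi_\alpha-\B\chi_\alpha(\B Y)$ and $r=|\B x-\B Y|$, so that $|\tilde{\B\chi}|\lesssim r/R$. The field $\B w={\cal L}_{\tilde{\B\chi}}\B\psi={\cal P}\B\nabla\cdot(\tilde{\B\chi}\B\psi)$ obeys
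$$
|\nabla^k\B w|\lesssim\frac{\ell}{R}\,(\ell+r)^{-4-k}\ ,\qquad k=1,2\ .
$$
For $r\le2\ell$ this is (\ref{press}). For $r>2\ell$ it holds because the kernel of $\nabla^k{\cal P}\B\nabla$ is $O(r^{-4-k})$ and $\|\tilde{\B\chi}\B\psi\|_1\lesssim\ell/R$. Thus $R^2\tilde{\B\chi}\cdot\B\nabla\B w$, which has zero mean, satisfies the hypothesis of (\ref{test}) up to a constant, and $|(\B u,{\cal L}^2_{\tilde{\B\chi}}\B\psi)|\lesssim U_*/R^2$. Multiply by $\ep^2U_R(\B y)/R^2$, integrate over $\B y$ and use (\ref{largesum}). The total is $\lesssim U_*^2/(h\ell)$.

\medskip\noindent{\bf Small eddies in $I_2$}:
For $R\le\ell$ only $|\B y-\B Y|\le2\ell$ contributes. The balls that define $U_R(\B y)$ then lie inside $B(\B Y,4\ell)$, so that $\int U_R^2\,d\B y\lesssim\ell^3V^2$ over this range. By (\ref{small}) the total is
$$
\lesssim\sum_{R\le\ell}\frac{KR^h}{\ell^4}\int_{B(\B Y,2\ell)}U_R(\B y)\,d\B y\lesssim\frac{U_*V}{h\ell}\ .
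$$

\noindent{\bf The term $I_3$}:
By (\ref{test}) and (\ref{start}) the viscous part is $\lesssim\nu U_*/\ell^2\le U_*^2/\ell$. The forcing part is $\lesssim F\ell\le(F/K^2)U_*^2/\ell$.

\medskip
Since $U_*\lesssim V$, all these terms are $\lesssim(h^{-1}+F/K^2)U_*V/\ell$. The clock (\ref{clock}) ensures that $\int V\,dt/\ell\le\tau$. Therefore, by (\ref{tau}),
\begin{equation}
\int_{t_0}^{t_1}|I_1+I_2+I_3|\,dt\le Cc_0\,U_*\ .
\label{errors}
\end{equation}

\subsection{Steering the noise}

We now shift the noise so as to cancel the term with $\B b$ in \Eq{dX}. Fix a small $\delta_0>0$. Approximating a vector potential of $\B b^s$ by polynomials, we obtain solenoidal polynomial fields $\tilde{\B b}^s$, continuous in $s$ and of bounded degree, that are within $\delta_0$ of $\B b^s$ in $C^1$ on the unit ball. Because $\B b^s(0)=0$, we can arrange that $\tilde{\B b}^s(0)=0$.

Let $R_*$ be the power of 2 in $[5\ell,10\ell)$, which is one of the scales of the noise. On polynomials of bounded degree, convolution with $G_{R_*/\ell}$ is the identity plus an operator that lowers the degree, so it is invertible. Hence $\tilde{\B b}^s=\B\nabla\times(G_{R_*/\ell}*\B A^s)$ for polynomials $\B A^s$ with bounded coefficients. Define
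\begin{equation}
\B\beta(\B y)=\frac{\dot s\,\ell^2}{\ep R_*^3\sqrt{U_{R_*}(\B y)}}\;O\B A^s\big(O^{-1}(\B y-\B Y)/\ell\big)
\quad\hbox{for }|\B y-\B Y|\le\ell+R_*\ ,\quad t_0\le t\le t_1\ .
\end{equation}
Let $\beta_\alpha$ be the $i$th component of this vector for $\alpha=(R_*,\B y,i)$, and zero in all other cases. By \Eq{eddies},
$$
\int\B\sigma_\alpha\beta_\alpha\,d\alpha=\ep R_*^3\,\B\nabla\times\big[G_{R_*}*(\sqrt{U_{R_*}}\,\B\beta)\big]\ .
$$
On $B(\B Y,\ell)$ this is the field $\B b$ with $\B b^s$ replaced by $\tilde{\B b}^s$. It vanishes at $\B Y$, so $\int\B c_\alpha\beta_\alpha\,d\alpha=0$. For the points $\B y$ involved, $B(\B y,2R_*)$ contains $B(\B Y,4\ell)$, and thus $U_{R_*}(\B y)\gtrsim V$. Consequently
\begin{equation}
\int_{t_0}^{t_1}\!\!\int\beta_\alpha^2\,d\alpha\,dt\lesssim\int_{t_0}^{t_1}\frac{\ell\,\dot s^2}{\ep^2V}\,dt\le\frac1{\ep^2\tau}\ .
\label{action}
\end{equation}

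By Girsanov's theorem \cite{DZ} there is a probability $Q$ under which $W-\beta_\alpha\,d\alpha\,dt$ is a white noise. All averages in the rest of this section are conditioned on the past at $t_0$. By (\ref{action}) the density ${\cal Z}$ of $Q$ obeys $\langle{\cal Z}^2\rangle\le\exp[C/(\ep^2\tau)]$. Under $Q$ the term with $\B b$ in \Eq{dX} is cancelled up to a remainder which, by (\ref{test}), is $\lesssim\delta_0\dot sU_*$. The stopped stochastic integral is bounded, because of (\ref{range}) and (\ref{errors}), and so has zero mean. Hence
$$
\langle X(t_1)\rangle_Q\ge[1-C(c_0+\delta_0)]\,U_*\ge\tfrac12(1+\sqrt\lambda)\,U_*\ ,
$$
once $c_0$ and $\delta_0$ are fixed small enough.

Let $E$ be the event that $N_h=\gamma K$ at $t_1$. Outside $E$ either $X(t_1)=U_*/2$, or $s=1$ and (\ref{gain}) gives $X(t_1)\le\lambda\gamma U_*$. In both cases $X(t_1)\le\sqrt\lambda\,U_*$. On $E$ we still have $X(t_1)\lesssim U_*$. It follows that $Q(E)$ is bounded below by a positive constant. Finally, by the Cauchy-Schwarz inequality,
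$$
{\rm Prob}(E)\ge Q(E)^2/\langle{\cal Z}^2\rangle\ge\exp[-C_2/(\ep^2\tau)]\ ,
$$
which proves the amplification step.

\section{From Rare Events to the Scaling Exponents}
\label{exponents}

Suppose that (\ref{hyp}) holds with some $\zeta$ in the range $80\le\zeta\le n$. Smaller values already satisfy (\ref{main}) if $C\ge80$. Put
\begin{equation}
h=\frac{\zeta}{4n}\le\frac14\ ,\qquad q=\frac n2\ .
\end{equation}
We shall derive an upper and a lower bound on the tail of $N_h$ and compare them. In this section $C'$ may depend on everything except $\nu$, the shell index $j$, and the parameters $m$ and $\Lambda$ introduced below.

\subsection{The upper bound}

The average of $\B e\,\{[\B u(\B x+R\B e)-\B u(\B x)]\cdot\B e\}$ over the directions $\B e$ acts on solenoidal fields as the Fourier multiplier
$$
\frac14\int_{-1}^1(1-\mu^2)\,[\cos(R|\B k|\mu)-1]\,d\mu\ .
$$
This is smooth and strictly negative for $\B k\ne0$. Taking $R=2^{-j}$ and inverting it on the $j$th shell, we obtain from (\ref{hyp})
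\begin{equation}
\int_0^T\langle\|\B u_j\|_n^n\rangle\,dt\le C'2^{-j\zeta}\ ,\qquad\int_0^T\langle|\B u|_h^n\rangle\,dt\le C'\ .
\label{shells}
\end{equation}
The second estimate follows from the first by Bernstein's inequality $\|\B u_j\|_\infty\lesssim2^{3j/n}\|\B u_j\|_n$, since $hn+3<\zeta$.

To pass from time averages to a supremum we use the equations of motion. A component $Z$ of $\B u_j(\B x,t)$ has the form $(\B u,\B\varphi)$ with $\B\varphi$ solenoidal and $\|\B\varphi\|_{C^4}\lesssim2^{7j}$. By (\ref{weak}), (\ref{holder}) and (\ref{small}), its drift $D$ and its rate of quadratic variation $\Sigma$ satisfy
$$
|D|\le C'2^{7j}(1+|\B u|_h^2)\ ,\qquad\Sigma\le C'2^{14j}|\B u|_h^3\ .
$$
Divide $[0,T]$ into intervals of length $\Delta=2^{-16j}T$, and bound $|Z|$ on each by its average plus its oscillation. The H\"older and Burkholder-Davis-Gundy inequalities give
$$
\big\langle\sup_t|Z|^q\big\rangle\le C'\int_0^T\big\langle\Delta^{-1}|Z|^q+\Delta^{q-1}|D|^q+\Delta^{q/2-1}\Sigma^{q/2}\big\rangle\,dt\ .
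$$
By (\ref{shells}) the last two terms contribute at most $C'2^{j(16-q)}$. After integration over $\B x$ the first contributes at most $C'2^{j(16-\zeta/2)}$. Since $q\ge\zeta/2$, Bernstein's inequality yields
$$
\big\langle\sup_t\|\B u_j\|_\infty^q\big\rangle\le C'2^{j(19-\zeta/2)}\ .
$$
Multiply by $2^{2hqj}=2^{j\zeta/4}$ and sum over $j$. The sum converges because $\zeta\ge80$, and so
\begin{equation}
\Big\langle\sup_{0\le t\le T}N_{2h}^{\,q}\Big\rangle\le C'\ .
\label{upper}
\end{equation}
Each shell is continuous in time, so (\ref{upper}) also gives the continuity in $|\cdot|_h$ that was assumed in Sect.~\ref{cost}.

\subsection{The lower bound}

Since $\|\B u\|_{H^{-1}}\lesssim N_h$, assumption (\ref{init}) provides $K_0>0$ such that initially $N_h\ge K_0$ with probability at least $c_*$. Let $K_m=\gamma^mK_0$. Choose numbers $\tau_m$ that obey (\ref{tau}) with $K=K_m$, such that
$$
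\sum_mC_1\tau_m/K_m\le T\ ,\qquad\tau_m=c_0h/2\quad\hbox{for all large }m\ .
$$
This is possible because $K_m$ grows geometrically. Let $T_m$ be the first time at which $N_h\ge K_m$, and put
$$
P_m=\liminf_{\nu\to0}\ {\rm Prob}\Big\{T_m\le\sum_{i<m}C_1\tau_i/K_i\Big\}\ ,\qquad P_0\ge c_*\ .
$$

Fix a large $\Lambda$. By (\ref{upper}), $N_{2h}\le\Lambda$ at the time $T_m$, except with probability $C'\Lambda^{-q}$. In that case rings of size $\ell<(K_0/\Lambda)^{1/h}$ contribute less than $K_0$ to (\ref{norm}), so the supremum is attained at a size bounded below independently of $\nu$. For small enough $\nu$ the maximizing ring therefore satisfies (\ref{start}), and the amplification step applies. Letting first $\nu\to0$ and then $\Lambda\to\infty$ we find
\begin{equation}
P_{m+1}\ge P_m\exp[-C_2/(\ep^2\tau_m)]\ .
\label{lower}
\end{equation}

On the other hand $N_h\le N_{2h}$, so (\ref{upper}) gives $P_m\le C'\gamma^{-mq}$. As $m\to\infty$ this is compatible with (\ref{lower}) only if
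$$
q\ln\gamma\le\frac{2C_2}{c_0\,\ep^2h}\ .
$$
But $qh=\zeta/8$. The order $n$ has dropped out, and
\begin{equation}
\zeta\le\frac{16\,C_2}{c_0\ln\gamma}\;\frac1{\ep^2}\ .
\end{equation}
This completes the proof of (\ref{main}).

\section{Final Remarks}

Random advection, the source of anomalous scaling in the linear models, keeps its effect when it is an arbitrarily small addition to the Navier-Stokes nonlinearity. The bound (\ref{main}) is the same for all forcings and initial states, and it excludes $\zeta_n=nh$ for every $h>0$. It follows that Kolmogorov scaling at all orders cannot be derived from the properties that \Eq{NS} shares with the Navier-Stokes equations, such as incompressibility, the energy balance, and Galilean and scale invariance. If that scaling held at $\ep=0$, it would be structurally unstable.

The result has definite limits. The rare events in the proof are produced by the noise, and we have shown only that the nonlinearity cannot prevent them. The bound diverges as $\ep\to0$ and says nothing about the unperturbed equations. It is one-sided, and we have not evaluated its constant, so it gives neither the measured low-order exponents nor the saturation levels of Refs.~\cite{ISY,GB}. Since the pressure can amplify the velocity itself, it also leaves open whether the exponents level off or eventually decrease.

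The noise was needed only for the amplification step of Sect.~\ref{cost}. The arguments of Sect.~\ref{exponents} hold for $\ep=0$ as well. To rule out Kolmogorov scaling for the unperturbed equations it would be enough to prove such a step for them, at a single $h<1/3$, with a probability that does not vanish as $K$ grows and with durations that add up to a finite time. Whether the intrinsic randomness of turbulence supplies this is the remaining challenge.

\end{document}
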